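\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\nrm}[1]{\|#1\|_{\bT}}
\DeclareMathOperator{\inter}{int}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Siegel domains of prescribed shape]{Siegel domains of prescribed shape for complex H\'enon maps}
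\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded pseudoconvex Reinhardt domain in $\bC^2$ containing the origin is biholomorphic to a Fatou component of a volume-preserving quadratic H\'enon map, by a map which is smooth up to the boundary. In particular the ball and the bidisc both occur, which answers a question of Bedford.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fatou components of H\'enon maps}
A H\'enon map of degree $d\geq 2$ is an automorphism of $\bC^2$ of the form $f(x,y)=(P(x)-by,x)$, where $P$ is a polynomial of degree $d$ and $b\neq 0$ is the Jacobian. Write $K^+$ and $K^-$ for the sets of points with bounded forward and backward orbit. The Fatou set of $f$ is $\bC^2\setminus\partial K^+$, and its Julia set is $J=\partial K^+\cap\partial K^-$.

The map is called conservative if $|b|=1$. In that case every component $U$ of $\inter K^+$ is bounded and periodic, and the closure in $\mathrm{Aut}(U)$ of the group generated by the return map is a compact abelian Lie group of dimension $1$ or $2$, see \cite{FM,BS2,FS}. One calls $U$ a rotation domain, and this dimension its rank. The basic examples are Siegel domains, which surround a linearizable fixed point whose multipliers have modulus one.

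\subsection{Reinhardt models}
A Reinhardt domain is a connected open subset of $\bC^2$ which is invariant under rotation of each coordinate. By work of Barrett--Bedford--Dadok \cite{BBD}, a rotation domain of rank $2$ is biholomorphic to a pseudoconvex Reinhardt domain, on which the return map becomes a rotation. The model contains the origin exactly when the return map has a fixed point in $U$.

In one variable all Siegel discs are conformally equivalent. Reinhardt domains, in contrast, have infinitely many moduli \cite{Sunada}, while H\'enon maps of a given degree have finitely many. Bedford asked which models actually appear; see \cite{Bedford} and his contribution to the problem list \cite{problems}. We paraphrase his question as follows.

\begin{problem}\label{problem}
Which Reinhardt domains are biholomorphic to a rank $2$ rotation domain of a conservative H\'enon map? In particular, does the ball occur, or the bidisc?
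\end{problem}

To our knowledge, the biholomorphism type had not been determined for any such rotation domain. For transcendental automorphisms, where one has the freedom of approximation theory, Boc Thaler \cite{BT} realized the ball as a wandering Fatou component.

Fix a monic polynomial $q(x)=\sum_{j=2}^dc_jx^j$ of degree $d\geq2$, for example $q(x)=x^2$. For $\alpha\in\bT^2=\bR^2/\bZ^2$ put $\lambda_j=e^{2\pi i\alpha_j}$ and $\Lambda_\alpha=\mathrm{diag}(\lambda_1,\lambda_2)$, and consider
\begin{equation}\label{family}
f_\alpha(x,y)=\big((\lambda_1+\lambda_2)x+q(x)-\lambda_1\lambda_2\,y,\ x\big).
\end{equation}
This conservative H\'enon map fixes the origin, with multipliers $\lambda_1,\lambda_2$. We show that these two real parameters already produce every possible model with a fixed point.

\begin{theorem}\label{main}
Let $D\subset\bC^2$ be a bounded pseudoconvex Reinhardt domain containing the origin. For a dense set of $\alpha\in\bT^2$, the origin lies in a rank $2$ rotation domain $U_\alpha$ of $f_\alpha$, and there is a biholomorphism
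\[
h\colon D\to U_\alpha\qquad\text{with}\qquad f_\alpha\circ h=h\circ\Lambda_\alpha .
\]
Moreover, $h$ extends to a homeomorphism $\overline D\to\overline{U_\alpha}$, and all its derivatives extend continuously to $\overline D$.
\end{theorem}

The assumptions on $D$ are also necessary, so we obtain a classification.

\begin{corollary}\label{classification}
Fix $d\geq 2$. A Reinhardt domain in $\bC^2$ containing the origin is biholomorphic to a rank $2$ rotation domain of a conservative H\'enon map of degree $d$ if and only if it is bounded and pseudoconvex. In particular, the ball and the bidisc occur in every degree.
\end{corollary}

This settles the second question in Problem \ref{problem}, and the first one for all models that contain the origin. We do not treat models without a fixed point; see \S\ref{exotic}.

\subsection{Smooth boundaries}
Bedford--Kim \cite{BK} proved that $\partial K^+$ is never a $C^1$ manifold. The boundary of a single Fatou component can nevertheless be very regular.

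\begin{corollary}\label{smooth}
In every degree $d\geq2$ there is a conservative H\'enon map with a bounded, strictly convex, invariant Fatou component whose boundary is $C^\infty$. The Julia set of this map contains a smoothly embedded invariant $3$-sphere.
\end{corollary}

In one variable, Siegel discs with smooth boundary were found by P\'erez-Marco \cite{PM} for germs, and by Avila--Buff--Ch\'eritat \cite{ABC} for quadratic polynomials.

\subsection{Ideas from the proofs}

\subsubsection*{Resonances and semicontinuity}
We follow the strategy by which Filip--Tosatti \cite{FT} solved Ogus's problem on elliptic curves in rational surfaces, and whose ancestry goes back to Cremer \cite{Cremer}. They construct the formal linearization over a whole algebraic family, with coefficients that are meromorphic in the parameter. They measure it by a supremum over the coefficients, rather than a limsup, which gives a semicontinuous radius function. An algebraic argument shows that linearization fails at a dense set of resonant parameters, and Baire's theorem then gives divergence at a generic parameter.

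We want the linearization $H=\sum H_kz^k$ to diverge outside $\overline D$ and to converge inside. So we use one semicontinuous function $S_p(H)=\sup_k|H_k|p^k$ for each point $p\in\bR^2_{>0}$ outside $\overline D$. We apply Baire's theorem in a space of pairs $(\alpha,H)$ whose topology controls $H$ on $\overline D$.

\subsubsection*{Comparison with one variable}
The idea of lowering the radius of convergence while keeping control on a smaller disc is due to Buff--Ch\'eritat and Avila \cite{Avila,ABC}. In their setting the domain of convergence is described by one number, which can be adjusted by an intermediate value argument. In ours it is described by a convex set in the plane of $(\log|z_1|,\log|z_2|)$, and one must remove a given point from this set without damaging it elsewhere. The next two steps do this, and they are the new part of the argument.

\subsubsection*{Poles in every direction}
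A resonance $\lambda^m=1$, with $m\in\bN^2$, affects the monomials $z^{lm}z_j$, so it can only be expected to cut the domain along a level set of $|z^m|$. We therefore need resonances in a dense set of directions $m$ that really are poles. We find them by following the complex curve $\lambda^m=1$ to infinity, where the leading terms of the obstruction all have the same sign.

\subsubsection*{Approaching a resonance}
We move towards the resonance by repeatedly halving the distance to it. Choose $m$ so that $|z^m|$ is exponentially smaller on $D$ than at $p$. As long as $S_p$ stays below a given threshold, Cauchy's estimate at $p$ shows that the resonant terms are exponentially small on $D$, so the next halving hardly changes the linearization there. Because of the pole, the threshold is crossed after a number of steps which is polynomial in $|m|$. We stop at the first crossing.

\subsubsection*{Paper outline}
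Section \ref{sec2} fixes notation and recalls the facts that we quote. Section \ref{sec3} studies the formal linearization and its poles. Section \ref{sec4} contains the estimates, and Section \ref{sec5} the proofs of Theorem \ref{main} and its corollaries. Some questions are collected in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
We write $\bN=\{0,1,2,\dots\}$ and $e_1,e_2$ for the standard basis of $\bZ^2$. For $k\in\bZ^2$ we put $|k|=|k_1|+|k_2|$ and $z^k=z_1^{k_1}z_2^{k_2}$. The distance from $x\in\bT=\bR/\bZ$ to $0$ is $\nrm{x}$, so that
\[
4\nrm{x}\leq|e^{2\pi ix}-1|\leq2\pi\nrm{x}.
\]
On $\bT^2$ we use the distance $|\alpha-\beta|=\max_j\nrm{\alpha_j-\beta_j}$.

We call $\alpha\in\bT^2$ \emph{nonresonant} if $k\cdot\alpha\neq0$ in $\bT$ for all $k\in\bZ^2\setminus\{0\}$. We call it \emph{Diophantine} if it lies in one of the sets
\[
\DC(\gamma,\tau)=\{\alpha:\ \nrm{k\cdot\alpha}\geq\gamma|k|^{-\tau}\text{ for all }k\in\bZ^2\setminus\{0\}\},\qquad 0<\gamma\leq 1\leq\tau .
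\]
Diophantine vectors have full measure, so they are dense.

For $r\in\bR^2_{>0}$ let $\bD(r)=\{|z_1|<r_1,\ |z_2|<r_2\}$. A set $W\subset\bC^2$ is \emph{complete} if $z\in W$ and $|z'_j|\leq|z_j|$ for $j=1,2$ imply $z'\in W$. The domain of convergence of a power series is the interior of the set where it converges absolutely. It is open and complete.

\subsection{Facts from the literature}

\begin{proposition}[{\cite[\S\S2.4--2.6, \S4.2]{Hormander}}]\label{reinhardt}
Let $D$ be a Reinhardt domain containing $0$. The Taylor series at $0$ of a holomorphic function on $D$ converges absolutely at every point of $D$. If $D$ is pseudoconvex, then it is complete and $\log D=\{x\in\bR^2:(e^{x_1},e^{x_2})\in D\}$ is convex.
\end{proposition}

\begin{proposition}[\cite{FM,BS1,BS2}]\label{henon}
For a H\'enon map, $K^+$ and $K^-$ are the zero sets of continuous nonnegative plurisubharmonic functions $G^+$ and $G^-$, and $K^+\cap K^-$ is compact. If the map is conservative, then $\inter K^+=\inter K^-$.
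\end{proposition}

In the conservative case the components of $\inter K^+$ are therefore bounded. They are also pseudoconvex, because $\inter K^+$ is the interior of the intersection of the pseudoconvex sets $\{G^+<\ve\}$.

\begin{proposition}[{H.~Cartan, see \cite[Ch.~5]{Narasimhan}}]\label{cartan}
The automorphisms of a bounded domain $U\subset\bC^2$ that fix a given point of $U$ form a compact group.
\end{proposition}

\subsection{Geometry of Reinhardt domains}

\begin{lemma}\label{geometry}
Let $D$ be a bounded pseudoconvex Reinhardt domain containing $0$.
\begin{itemize}
\item[(a)] Any two points of $D$ are joined in $D$ by a path whose length is at most $4$ times their Euclidean distance.
\item[(b)] Every Reinhardt domain that meets $\partial D$ contains a point of $\bQ^2_{>0}\setminus\overline D$.
\item[(c)] Let $p\in\bR^2_{>0}\setminus\overline D$, and let $W\supset\overline D$ be open and complete. There are a finite set $\mathcal R\subset\bR^2_{>0}$ and a vector $\nu\in\bR^2_{>0}$ such that the bidiscs $\bD(r)$, $r\in\mathcal R$, cover $\overline D$, and such that $\overline{\bD(r)}\subset W$ and $r^\nu<p^\nu$ for all $r\in\mathcal R$.
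\end{itemize}
\end{lemma}

\begin{proof}
(a) To go from $z$ to $z'$, first shrink the $j$-th coordinate to modulus $\min(|z_j|,|z'_j|)$ for $j=1,2$, then rotate along the shorter arcs, and then expand. By completeness the path stays in $D$. Its length is at most $(1+\pi/2)(|z_1-z_1'|+|z_2-z_2'|)$, and $(1+\pi/2)\sqrt2<4$.

(b) Let $z\in\partial D$ lie in the given domain. This domain then contains a rational point $p$ with $p_j>|z_j|$ for $j=1,2$. If $p$ were in $\overline D$, completeness would give $z\in D$.

(c) The point $\log p$ is outside the closure of the convex set $\log D$. Hence $\sup_{x\in\log D}\nu\cdot x<\nu\cdot\log p$ for some $\nu\in\bR^2$, and $\nu_1,\nu_2\geq0$ by completeness. Both coordinates are bounded above on $\log D$, so the inequality survives a small increase of $\nu_1$ and $\nu_2$, and we may take $\nu\in\bR^2_{>0}$. The set $W\cap\{|z_1|^{\nu_1}|z_2|^{\nu_2}<p^\nu\}$ is open and complete, and contains $\overline D$. Each of its points lies in a bidisc $\bD(r)$ whose closure it contains. We conclude by compactness of $\overline D$.
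\end{proof}

\section{Formal linearization}\label{sec3}

\subsection{The linearizing series in the family}

\subsubsection{Diagonal coordinates}
Let $B=\{\alpha\in\bT^2:\alpha_1\neq\alpha_2\}$. For $\alpha\in B$ the linear map $A_\alpha(z)=(z_1+z_2,\ \lambda_1^{-1}z_1+\lambda_2^{-1}z_2)$ is invertible, and
\[
F_\alpha(z):=A_\alpha^{-1}\circ f_\alpha\circ A_\alpha(z)=\Lambda_\alpha z+\frac{q(z_1+z_2)}{\lambda_1-\lambda_2}\,(\lambda_1,-\lambda_2).
\]
If $\alpha$ is nonresonant, then $\lambda^k\neq\lambda_j$ for all $k\in\bN^2$ with $|k|\geq2$. Solving degree by degree, we find a unique formal series $H_\alpha=\id+O(|z|^2)$ with
\begin{equation}\label{conj}
F_\alpha\circ H_\alpha=H_\alpha\circ\Lambda_\alpha .
\end{equation}
Since $\det DF_\alpha\equiv\lambda_1\lambda_2$, the series $\det DH_\alpha$ is invariant under $\Lambda_\alpha$. By nonresonance it is constant:
\begin{equation}\label{det}
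\det DH_\alpha\equiv1 .
\end{equation}

\subsubsection{Trees}
Let $\xi=\sum_k a_k(\alpha)z^k$ be the sum of the two components of $H_\alpha$, so that $a_0=0$ and $a_{e_1}=a_{e_2}=1$. By \eqref{family} and \eqref{conj}, we have $A_\alpha H_\alpha=(\xi,\xi\circ\Lambda_\alpha^{-1})$ and
\[
\xi\circ\Lambda_\alpha-(\lambda_1+\lambda_2)\xi+\lambda_1\lambda_2\,\xi\circ\Lambda_\alpha^{-1}=q(\xi).
\]
Thus for $|k|\geq2$,
\[
\Delta_ka_k=\sum_{j=2}^dc_j\sum_{k^1+\dots+k^j=k}a_{k^1}\cdots a_{k^j},
\qquad\text{where }\ \Delta_k=\lambda^{-k}(\lambda^k-\lambda_1)(\lambda^k-\lambda_2).
\]
Iterating this recursion gives the usual tree expansion
\begin{equation}\label{trees}
a_k=\sum_{T}\ \prod_{v}\frac{c_{j(v)}}{\Delta_{k(v)}} .
\end{equation}
The sum is over planar rooted trees $T$ whose leaves are labelled by $e_1$ or $e_2$, with labels adding up to $k$. The product is over the internal vertices $v$ of $T$, including the root. Each of them has $j(v)\in\{2,\dots,d\}$ children, and $k(v)$ is the sum of the labels of the leaves descending from $v$.

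\subsection{Poles along resonances}

\subsubsection{Admissible resonances}\label{admissible}
We say that $m\in\bN^2$ is \emph{admissible} if $m_1,m_2$ are positive and coprime and $d-1$ divides $|m|$. From now on $n$ always denotes $|m|$.

Every $\nu\in\bR^2_{>0}$ with $\nu_1+\nu_2=1$ is a limit of vectors $m/n$ with $m$ admissible and $n\to\infty$. Indeed, take for $m_1$ a large prime. Then take $m_2\equiv-m_1 \pmod{d-1}$ within $2d$ of $m_1\nu_2/\nu_1$ and not divisible by $m_1$.

The set $L_m=\{\alpha\in\bT^2:m\cdot\alpha=0\}$ is a circle, parametrized by
\begin{equation}\label{param}
\lambda_1=s^{m_2},\qquad\lambda_2=s^{-m_1},\qquad|s|=1 .
\end{equation}
Let $\mu_m$ be its Haar probability measure. If $k\notin\bZ m$, then $\alpha\mapsto k\cdot\alpha$ is a nontrivial character of $L_m$, so it sends $\mu_m$ to Lebesgue measure on $\bT$. In particular, by Weyl's criterion, $\mu_m$ tends to Lebesgue measure on $\bT^2$ as $n\to\infty$.

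\subsubsection{The obstruction}
The factor $\Delta_{m+e_1}$ vanishes on $L_m$. Put $\omega_m=\Delta_{m+e_1}a_{m+e_1}$. This is the rational function of $(\lambda_1,\lambda_2)$ obtained from \eqref{trees} by omitting the denominator at the root. It involves only the $\Delta_k$ with $k$ in the set
\[
I=\{k\in\bN^2:2\leq|k|\leq n\}.
\]
The degree and the leading coefficient of a rational function of $s$ will refer to its expansion at $s=\infty$.

\begin{proposition}\label{pole}
Let $m$ be admissible. After the substitution \eqref{param}, each $\Delta_k$ with $k\in I$ has leading coefficient $\pm1$, and $\omega_m$ is a nonzero rational function of $s$ whose leading coefficient is an integer.
\end{proposition}

\begin{proof}
Put $w(k)=m_2k_1-m_1k_2$. Then
\[
\Delta_k=s^{w(k)}+s^{m_2-m_1-w(k)}-s^{m_2}-s^{-m_1}.
\]
For $k\in I$, the coordinates of $k-e_j$ add up to a number between $1$ and $n-1$. Hence $k-e_j\notin\bZ m$, that is, $w(k)\neq m_2,-m_1$. Call $k$ \emph{central} if $-m_1<w(k)<m_2$. If $k\in I$ is central, the leading term of $\Delta_k$ is $-s^{m_2}$. Otherwise it is $s^e$ for some $e>m_2$.

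A tree contributing to $\omega_m$ has $n+1$ leaves, so $\sum_v(j(v)-1)=n$. It therefore has at least $\ell=n/(d-1)$ internal vertices, and its contribution has degree at most $-m_2(\ell-1)$. Equality holds exactly when all internal vertices have $d$ children and $k(v)$ is central for every internal vertex other than the root. Since $c_d=1$, each such tree contributes the same leading coefficient $(-1)^{\ell-1}$. So it is enough to exhibit one of them.

Start from $k^0=e_1$. Set $k^{i+1}=k^i+e_2$ if $w(k^i)>0$, and $k^{i+1}=k^i+e_1$ otherwise. By induction,
\[
-m_1<w(k^i)\leq m_2\qquad\text{and}\qquad w(k^i)\equiv(i+1)m_2\pmod n .
\]
The interval $(-m_1,m_2]$ contains exactly $n$ integers, and $m_2$ is prime to $n$. Hence $w(k^i)=m_2$ if and only if $n$ divides $i$. It follows that $k^1,\dots,k^{n-1}$ are central and that $k^n=m+e_1$.

Now let $v_0$ be a leaf labelled $e_1$. For $1\leq i\leq\ell$, let the children of $v_i$ be $v_{i-1}$ and $d-1$ new leaves, labelled so that $k(v_i)=k^{i(d-1)}$. The tree with root $v_\ell$ has the required properties.
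\end{proof}

We will need a quantitative form of this statement, but a very crude one suffices.

\begin{proposition}\label{large}
There is a constant $C$, depending only on $q$, such that for every admissible $m$ with $n$ large there is a set $E_m\subset L_m$ with $\mu_m(E_m)\leq C/n$ and the following property. If $\alpha^*\in L_m\setminus E_m$, and $\alpha$ is nonresonant with $|\alpha-\alpha^*|\leq2^{-n^5}$, then $|a_{m+e_1}(\alpha)|\geq e^{n^4}$.
\end{proposition}

\begin{proof}
Let $Q_m=\prod_{k\in I}\Delta_k^n$ and $P_m=Q_m\omega_m$. Our trees have at most $n$ internal vertices, so $P_m$ is a Laurent polynomial in $\lambda_1,\lambda_2$. There are at most $C^n$ trees, the set $I$ has at most $n^2$ elements, and each $\Delta_k$ is a signed sum of four monomials. Hence the absolute values of the coefficients of $P_m$ and $Q_m$ add up to at most $e^{Cn^3}$, and their exponents are at most $Cn^4$ in size. After increasing $C$, both functions are bounded by $e^{Cn^3}$ and are $e^{Cn^3}$-Lipschitz on $\bT^2$.

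By Proposition \ref{pole}, the substitution \eqref{param} turns $P_m$ into a Laurent polynomial in $s$ whose leading coefficient is a nonzero integer. Jensen's formula gives $\int\log|P_m|\,d\mu_m\geq0$. Therefore the set $E_m=\{\alpha\in L_m:|P_m(\alpha)|<e^{-n^4}\}$ satisfies $n^4\mu_m(E_m)\leq Cn^3$.

For $\alpha^*,\alpha$ as in the statement and $n$ large, we have $|P_m(\alpha)|\geq\frac12e^{-n^4}$ and $|\Delta_{m+e_1}(\alpha)|\leq2|\lambda^m-1|\leq4\pi n2^{-n^5}$. Thus
\[
|a_{m+e_1}(\alpha)|=\frac{|P_m(\alpha)|}{|Q_m(\alpha)\Delta_{m+e_1}(\alpha)|}\geq\frac{2^{n^5}e^{-n^4-Cn^3}}{8\pi n}\geq e^{n^4}.\qedhere
\]
\end{proof}

\subsection{A chain of parameters leading to a pole}
For $0<\gamma\leq\frac14$, $\tau\geq1$ and $0<\delta\leq1$, let $\DC_m(\gamma,\tau,\delta)$ be the set of $\beta\in\bT^2$ such that
\begin{equation}\label{relative}
\nrm{k\cdot\beta}\geq\gamma|k|^{-\tau}\ \text{ for }k\in\bZ^2\setminus\bZ m,
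\qquad
\nrm{lm\cdot\beta}\geq\frac{\delta}{4l}\ \text{ for }l\geq1 .
\end{equation}
Note that $\DC_m(\gamma,\tau,\delta)\subset\DC(\gamma\delta,\tau)$.

\begin{proposition}\label{chain}
For every Diophantine $\alpha^0$ there are $\gamma\in(0,\frac1{16}]$ and an integer $\tau\geq8$ with the following property. Let $\tau'\geq\tau+2$ be an integer, let $\rho>0$ be small enough, and let $m$ be admissible with $n$ large enough in terms of $\tau'$ and $\rho$. Put
\[
N=n^5,\qquad\delta_i=\big(2^in^{\tau'}+\sqrt2\big)^{-1}.
\]
Then there are $\alpha^1,\dots,\alpha^N$, all within $2\rho$ of $\alpha^0$, such that:
\begin{itemize}
\item[(a)] $\alpha^i\in\DC_m(\gamma,\tau,\delta_i)$ for $1\leq i\leq N$, and $|\alpha^i-\alpha^{i-1}|\leq\delta_i$ for $2\leq i\leq N$;
\item[(b)] $\alpha^1\in\DC(\gamma,\tau')$;
\item[(c)] $|a_{m+e_1}(\alpha^N)|\geq e^{n^4}$.
\end{itemize}
\end{proposition}

\begin{proof}
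Suppose $\alpha^0\in\DC(\gamma_0,\tau_0)$, where $\gamma_0\leq\frac14$ and $\tau_0\geq1$ is an integer. Set $\gamma=\gamma_0/4$ and $\tau=3\tau_0+5$. We will take
\[
\alpha^i=\alpha^*+(\delta_i/m_1,\,0)
\]
for a suitable $\alpha^*\in L_m\setminus E_m$ with $|\alpha^*-\alpha^0|<\rho$. Since $\delta_i\leq\delta_{i-1}\leq2\delta_i$, the claims about distances hold for large $n$.

\smallskip\noindent
{\bf Multiples of $m$.} We have $m\cdot\alpha^i=\delta_i$. Let $l\geq 1$, and let $j\in\{0,\dots,l\}$ be the integer nearest to $l\delta_i$. If $j=0$ then $\nrm{l\delta_i}\geq\delta_i$. If $j\geq1$ then
\[
\nrm{l\delta_i}=\delta_i\,\big|l-j2^in^{\tau'}-j\sqrt2\big|\geq\delta_i\nrm{j\sqrt2}\geq\frac{\delta_i}{4j}\geq\frac{\delta_i}{4l}.
\]
So the second condition in \eqref{relative} holds for any choice of $\alpha^*$.

\smallskip\noindent
{\bf The choice of $\alpha^*$.} We require in addition that
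\begin{align}
\nrm{k\cdot\alpha^*}&\geq2\gamma|k|^{-\tau}&&\text{for all }k\notin\bZ m,\label{req1}\\
\nrm{k\cdot\alpha^i}&\geq\gamma|k|^{-\tau}&&\text{for all }k\notin\bZ m\text{ with }|k|>n,\text{ and }1\leq i\leq N.\label{req2}
\end{align}
Let $\kappa=(\gamma_0/2\rho)^{1/(\tau_0+1)}$. If $|\alpha^*-\alpha^0|<\rho$, then \eqref{req1} holds automatically for $|k|\leq\kappa$. By \S\ref{admissible}, the remaining $k$ exclude a set of $\mu_m$-measure at most
\[
\sum_{|k|>\kappa}4\gamma|k|^{-\tau}\leq C\kappa^{2-\tau}\leq C'\rho^3,
\]
where $C'$ depends only on $\gamma_0,\tau_0$. In the same way, \eqref{req2} excludes a set of measure at most $CNn^{2-\tau}\leq C/n$. Also $\mu_m(E_m)\leq C/n$. On the other hand, the $\mu_m$-measure of $\{|\alpha-\alpha^0|<\rho\}$ tends to $4\rho^2$ as $n\to\infty$. So a point $\alpha^*$ with all these properties exists when $\rho$ is small and $n$ is large.

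\smallskip\noindent
{\bf Conclusion.} For $|k|\leq n$ and $n$ large we have $\nrm{k\cdot(\alpha^i-\alpha^*)}\leq n^{1-\tau'}\leq\gamma n^{-\tau}$. Together with \eqref{req1} and \eqref{req2}, this gives the first condition in \eqref{relative}, and (a) follows. Part (b) follows from (a), because $\delta_1/(4l)\geq1/(16\,l\,n^{\tau'})\geq\gamma|lm|^{-\tau'}$. Finally $|\alpha^N-\alpha^*|\leq2^{-N}$, so (c) follows from Proposition \ref{large}.
\end{proof}

\section{Convergence and the size functions}\label{sec4}

\subsection{The size functions}
Let $H$ be a formal map with components $\sum_kH_{j,k}z^k$, $j=1,2$. For $p\in\bR^2_{>0}$ define
\[
S_p(H)=\sup_{j,k}|H_{j,k}|\,p^k\in[0,+\infty].
\]
The functions $1/S_p$ take the place of the radius function of \cite{FT}. The following properties are immediate from the definition.
\begin{itemize}
\item[(S1)] $S_p$ is lower semicontinuous for coefficientwise convergence.
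\item[(S2)] If $H$ converges absolutely at $p$, then $S_p(H)<\infty$.
\item[(S3)] If $S_p(H)\leq M$ and $t>1$, then both components of $H$ converge on $\bD(p/t)$ and are bounded there by $M(1-1/t)^{-2}$.
\end{itemize}

\subsection{A quantitative Siegel theorem}

\subsubsection{Norms}
Fix $r\in\bR^2_{>0}$. In this section $\bC^2$ carries the norm $|z|=\max_j|z_j|/r_j$. We write $\bD_t=\bD(tr)$ for its ball of radius $t$, and $\|u\|_t=\sup_{\bD_t}|u|$. A bound on $\|u\|_t$ for a formal series $u$ includes the assertion that $u$ converges on $\bD_t$. All radii $t$ will lie in $[1,2]$. Diagonal matrices commute with $\Lambda_\alpha$, so in estimates we may rescale to $r=(1,1)$. By Cauchy's inequality, $u$ is $\sigma^{-1}\|u\|_t$-Lipschitz on $\bD_{t-\sigma}$.

\subsubsection{The homological equation}
For $\alpha$ nonresonant and $u=O(|z|^2)$, the equation
\begin{equation}\label{homological}
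v\circ\Lambda_\alpha-\Lambda_\alpha v=u
\end{equation}
has the formal solution $v=O(|z|^2)$ with $v_{j,k}=u_{j,k}/(\lambda^k-\lambda_j)$. If $\alpha\in\DC(\gamma,\tau)$, then $|\lambda^k-\lambda_j|\geq\gamma(2|k|)^{-\tau}$. Estimating term by term, we obtain for $1\leq t-\sigma<t\leq2$ that
\begin{equation}\label{smalldiv}
\|v\|_{t-\sigma}\leq\frac{\|u\|_t}{\gamma}\sum_{l\geq2}(l+1)(2l)^\tau e^{-l\sigma/2}\leq C_0\gamma^{-1}\sigma^{-\tau-2}\|u\|_t ,
\end{equation}
where $C_0\geq1$ depends only on $\tau$.

\subsubsection{Newton's method}
The next two statements are the classical proof of Siegel's theorem by rapid iteration, see e.g.\ \cite{Zehnder}. We give the details because we need the error to be bilinear in $u$ and $v$, and the smallness condition to be linear in $\gamma$.

\begin{lemma}\label{newton}
Suppose that $u,v=O(|z|^2)$ satisfy \eqref{homological} and $\|u\|_t,\|v\|_t\leq\sigma/2$. Then there is $u'=O(|z|^2)$ with
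\[
(\Lambda_\alpha+u)\circ(\id+v)=(\id+v)\circ(\Lambda_\alpha+u'),\qquad\|u'\|_{t-2\sigma}\leq2\sigma^{-1}\|u\|_t\|v\|_t .
\]
\end{lemma}

\begin{proof}
By \eqref{homological}, the required identity says that $u'(z)$ is a fixed point of
\[
\zeta\mapsto u(z+v(z))-u(z)-\big(v(\Lambda_\alpha z+\zeta)-v(\Lambda_\alpha z)\big).
\]
For $z\in\bD_{t-2\sigma}$, this map is $\frac12$-Lipschitz on $\{|\zeta|\leq\sigma\}$. Its value at $0$ has norm at most $\sigma^{-1}\|u\|_t|v(z)|\leq\sigma/4$. It therefore has a unique fixed point in this ball, which is holomorphic in $z$ and has norm at most $2\sigma^{-1}\|u\|_t|v(z)|$.
\end{proof}

\begin{proposition}\label{siegel}
There is a constant $C_1$, depending only on $\tau$, with the following property. Let $\alpha\in\DC(\gamma,\tau)$ and $1\leq t-\sigma<t\leq2$, and let $u=O(|z|^2)$ satisfy
\[
\theta:=C_1\gamma^{-1}\sigma^{-\tau-2}\|u\|_t\leq\sigma .
\]
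Then there is $\Phi=\id+O(|z|^2)$ with $(\Lambda_\alpha+u)\circ\Phi=\Phi\circ\Lambda_\alpha$ and $\|\Phi-\id\|_{t-\sigma}\leq\theta$.
\end{proposition}

\begin{proof}
Put $\sigma_i=2^{-i-3}\sigma$, $t_0=t$ and $t_{i+1}=t_i-3\sigma_i$, so that $t_i>t-\sigma$ for all $i$. Start with $u_0=u$. Given $u_i$, let $v_i$ solve \eqref{homological} with right side $u_i$, and put
\[
\eta_i=C_0\gamma^{-1}\sigma_i^{-\tau-3}\|u_i\|_{t_i}.
\]
By \eqref{smalldiv}, both $u_i$ and $v_i$ are bounded by $\eta_i\sigma_i$ on $\bD_{t_i-\sigma_i}$. If $\eta_i\leq\frac12$, Lemma \ref{newton} produces $u_{i+1}$ with $\|u_{i+1}\|_{t_{i+1}}\leq2\eta_i\|u_i\|_{t_i}$, so that $\eta_{i+1}\leq2^{\tau+4}\eta_i^2$. Take $C_1=2^{\tau+5}8^{\tau+3}C_0$. Then $\eta_0=2^{-\tau-5}\theta/\sigma\leq2^{-\tau-5}$, so the construction continues indefinitely and $\eta_i\leq2^{-i}\eta_0$.

The map $\id+v_i$ sends $\bD_{t_{i+1}}$ into $\bD_{t_i}$ and is $(1+\eta_i)$-Lipschitz there. Hence $\Phi_i=(\id+v_0)\circ\dots\circ(\id+v_i)$ is defined and $2$-Lipschitz on $\bD_{t_{i+1}}$. With $\Phi_{-1}=\id$, we get $\|\Phi_i-\Phi_{i-1}\|_{t_{i+1}}\leq2\eta_i\sigma_i$. So $\Phi_i$ converges uniformly on $\bD_{t-\sigma}$ to a map $\Phi$ with $\|\Phi-\id\|_{t-\sigma}\leq\eta_0\sigma\leq\theta$. The conjugacy equation is the limit, near $0$, of the identities $(\Lambda_\alpha+u)\circ\Phi_i=\Phi_i\circ(\Lambda_\alpha+u_{i+1})$.
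\end{proof}

For $r=(c,c)$ we have $\|F_\alpha-\Lambda_\alpha\|_2=O(c)$ as $c\to0$. So we recover Siegel's theorem: if $\alpha$ is Diophantine, then $H_\alpha$ converges near $0$.

\subsection{Moving the parameter}
We now look at $F_\beta$ in the coordinates that linearize $F_\alpha$.

\begin{lemma}\label{move}
Let $V\subset B$ be compact and $R\geq1$. There is $C=C(q,r,V,R)$ with the following property. Let $1\leq t-\sigma<t\leq2$ and $\alpha,\beta\in V$. Suppose that $\alpha$ is nonresonant, $\|H_\alpha\|_t\leq R$ and $C|\alpha-\beta|\leq\sigma^4$. Then the germ
\begin{equation}\label{defu}
u=H_\alpha^{-1}\circ F_\beta\circ H_\alpha-\Lambda_\beta=O(|z|^2)
\end{equation}
satisfies $\|u\|_{t-\sigma}\leq C\sigma^{-1}|\alpha-\beta|$.
\end{lemma}

\begin{proof}
Write $H=H_\alpha$. On $\bD_{t-\sigma/2}$ the matrix $DH$ has norm at most $2R/\sigma$ and is $16R/\sigma^2$-Lipschitz. By \eqref{det} its inverse is its adjugate, which has norm at most $4R/\sigma$. The map $g=F_\beta\circ H-F_\alpha\circ H$ vanishes at $0$ and satisfies $\|g\|_t\leq C'|\alpha-\beta|$, with $C'=C'(q,r,V,R)$.

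Let $z\in\bD_{t-\sigma}$ and $y=\Lambda_\alpha z$. By \eqref{conj}, the equation $H(y+\zeta)=F_\beta(H(z))$ says that $\zeta$ is a fixed point of
\[
\zeta\mapsto DH(y)^{-1}\Big(g(z)-\big(H(y+\zeta)-H(y)-DH(y)\zeta\big)\Big).
\]
This map is $\frac12$-Lipschitz on the ball $|\zeta|\leq\sigma^3/(128R^2)$. Its value at $0$ has norm at most $4R\sigma^{-1}|g(z)|$, which is less than half the radius of that ball if $C$ is large. So there is a fixed point $\zeta(z)$, holomorphic on $\bD_{t-\sigma}$, with $|\zeta(z)|\leq8R\sigma^{-1}|g(z)|$. In particular $\zeta(0)=0$, and so $u=\zeta+\Lambda_\alpha-\Lambda_\beta$ near $0$. This gives the extension of $u$ and the bound.
\end{proof}

\begin{corollary}\label{continuity}
Let $\alpha$ be nonresonant, let $1\leq t_1<t_0\leq2$, and suppose that $\|H_\alpha\|_{t_0}<\infty$. Then $\|H_\beta-H_\alpha\|_{t_1}\to0$ as $\beta\to\alpha$ within any fixed set $\DC(\gamma,\tau)$.
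\end{corollary}

\begin{proof}
Apply Lemma \ref{move} and then Proposition \ref{siegel}, both with $\sigma=(t_0-t_1)/2$. We obtain a map $\Phi$ that linearizes $\Lambda_\beta+u$, with $\|\Phi-\id\|_{t_1}=O(|\alpha-\beta|)$. By uniqueness of the formal solution of \eqref{conj}, $H_\beta=H_\alpha\circ\Phi$.
\end{proof}

\subsection{One step towards a resonance}
Along the chain of Proposition \ref{chain}, each step is as large as the Diophantine constant of its endpoint, so the preceding argument does not apply. A bound on $S_p$ supplies the missing smallness.

\begin{proposition}\label{step}
Fix $r,p\in\bR^2_{>0}$, a compact set $V\subset B$, and constants $t_0\in(1,2]$, $R\geq1$, $M>0$, $\eta>0$, $\gamma\in(0,\frac14]$, $\tau\geq1$. There is a constant $C_2$, depending only on these data and on $q$, with the following property. Let $m$ be admissible, let $0<\delta\leq1$ and $1\leq t-5\sigma<t\leq t_0$, and let $\alpha,\beta\in V$ with $\alpha$ nonresonant. Assume that:
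\begin{itemize}
\item[(i)] $(t_0^3r)^m\leq e^{-\eta n}p^m$;
\item[(ii)] $\|H_\alpha\|_t\leq R$ and $S_p(H_\alpha)\leq M$;
\item[(iii)] $\beta\in\DC_m(\gamma,\tau,\delta)$ and $|\alpha-\beta|\leq\delta$;
\item[(iv)] $\theta:=C_2\sigma^{-2\tau-8}(\delta+e^{-\eta n})\leq1$.
\end{itemize}
Then $\|H_\beta-H_\alpha\|_{t-5\sigma}\leq\theta$.
\end{proposition}

\begin{proof}
Put $\chi=\delta+e^{-\eta n}$. Below, $C$ denotes constants that depend only on the fixed data, and not on $m,\delta,\sigma,t$ or $C_2$. Each smallness hypothesis in the results we invoke follows from (iv), once $C_2$ is large compared with these constants.

\smallskip\noindent
{\bf Two bounds on the perturbation.} Let $u$ be the germ \eqref{defu}. Lemma \ref{move} gives
\begin{equation}\label{ubound}
\|u\|_{t-\sigma}\leq C\sigma^{-1}\delta .
\end{equation}
Next let $p'=p/t_0^2$. By (ii) and (S3), $H_\alpha$ is bounded by a constant $C$ on $\bD(t_0p')$. We apply Lemma \ref{move} a second time, with $(p',t_0,t_0-1)$ in place of $(r,t,\sigma)$. It shows that the same germ $u$ is bounded by $C\delta$ on $\bD(p')$. By Cauchy's inequality,
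\begin{equation}\label{resbound}
|u_{j,\,lm+e_j}|\leq C\delta\,(p')^{-lm}\qquad\text{for }l\geq1,\ j=1,2 .
\end{equation}

\smallskip\noindent
{\bf The homological equation.} Let $v$ solve $v\circ\Lambda_\beta-\Lambda_\beta v=u$. Write $v=v'+v''$, where $v'$ collects the terms of index $(j,k)$ with $k-e_j\in\bZ m$. Since $|k|\geq2$, these are the terms with $k=lm+e_j$ and $l\geq1$. By \eqref{relative}, their divisors have modulus at least $\delta/l$. By (i), we have $|z^m|\leq e^{-\eta n}(p')^m$ on $\bD_{t_0}$. The factor $\delta$ in \eqref{resbound} thus cancels the small divisor, and
\[
\|v'\|_{t_0}\leq C\sum_{l\geq1}l\,e^{-l\eta n}\leq Ce^{-\eta n}.
\]
The divisors in $v''$ have modulus at least $\gamma(2|k|)^{-\tau}$. The termwise estimate \eqref{smalldiv} and \eqref{ubound} give $\|v''\|_{t-2\sigma}\leq C\sigma^{-\tau-3}\delta$. Hence
\[
\|v\|_{t-2\sigma}\leq C\sigma^{-\tau-3}\chi .
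\]

\smallskip\noindent
{\bf Linearization.} By Lemma \ref{newton}, the map $\id+v$ conjugates $\Lambda_\beta+u$ to a map $\Lambda_\beta+u'$ with
\[
\|u'\|_{t-4\sigma}\leq C\sigma^{-\tau-5}\,\delta\,\chi .
\]
Since $\beta\in\DC(\gamma\delta,\tau)$, Proposition \ref{siegel} linearizes $\Lambda_\beta+u'$ by a map $\Phi$ with
\[
\|\Phi-\id\|_{t-5\sigma}\leq C_1(\gamma\delta)^{-1}\sigma^{-\tau-2}\|u'\|_{t-4\sigma}\leq C\sigma^{-2\tau-7}\chi\leq\sigma .
\]
Put $\Psi=(\id+v)\circ\Phi$. It maps $\bD_{t-5\sigma}$ into $\bD_{t-3\sigma}$, and $\|\Psi-\id\|_{t-5\sigma}\leq C\sigma^{-2\tau-7}\chi$. By formal uniqueness, $H_\beta=H_\alpha\circ\Psi$. Since $H_\alpha$ is $R/\sigma$-Lipschitz on $\bD_{t-\sigma}$, the claim follows.
\end{proof}

\section{Proof of the main theorem}\label{sec5}

\subsection{Making one size function large}
We can now make $S_p$ as large as we wish, while barely changing the linearization on any compact set that a monomial separates from $p$.

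\begin{proposition}\label{cut}
Let $\mathcal R\subset\bR^2_{>0}$ be finite, and let $p,\nu\in\bR^2_{>0}$ satisfy $r^\nu<p^\nu$ for all $r\in\mathcal R$. Let $\alpha^0$ be Diophantine, and suppose that the domain of convergence of $H_{\alpha^0}$ contains $\overline{\bD(r)}$ for all $r\in\mathcal R$. Then for all $M,\ve>0$ there is a Diophantine $\alpha$ such that:
\begin{itemize}
\item[(a)] $|\alpha-\alpha^0|<\ve$;
\item[(b)] for each $r\in\mathcal R$, the series $H_\alpha$ converges on $\bD(r)$ and is uniformly within $\ve$ of $H_{\alpha^0}$ there;
\item[(c)] $S_p(H_\alpha)>M$.
\end{itemize}
\end{proposition}

\begin{proof}
Statements about the norms $\|\cdot\|_t$ are meant for every $r\in\mathcal R$. As $\mathcal R$ is finite, it is enough to prove (b) in these norms. We may assume that $\ve<1$ and $\nu_1+\nu_2=1$.

\smallskip\noindent
{\bf Choices made before $m$.} Choose $t_0\in(1,2]$ so close to $1$ that $\|H_{\alpha^0}\|_{t_0}<\infty$ and $(t_0^3r)^\nu<p^\nu$ for all $r\in\mathcal R$. Fix $R\geq\|H_{\alpha^0}\|_{t_0}+1$ and $t_1\in(1,t_0)$. By \S\ref{admissible}, there are $\eta>0$ and a sequence of admissible $m$ with $n\to\infty$, all of which satisfy hypothesis (i) of Proposition \ref{step} for every $r\in\mathcal R$.

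Take $\gamma,\tau$ from Proposition \ref{chain} and put $\tau'=6(2\tau+8)+1$. Choose $\rho<\ve/2$ small enough for Proposition \ref{chain}, and such that $V=\{|\beta-\alpha^0|\leq2\rho\}$ is contained in $B$. By Corollary \ref{continuity} we can also arrange that
\begin{equation}\label{first}
\|H_\beta-H_{\alpha^0}\|_{t_1}<\ve/2\qquad\text{for all }\beta\in V\cap\DC(\gamma,\tau').
\end{equation}
Let $C_2$ be the largest of the constants that Proposition \ref{step} attaches to these data, as $r$ ranges over $\mathcal R$.

\smallskip\noindent
{\bf The choice of $m$.} Take $m$ in our sequence, and let $\alpha^1,\dots,\alpha^N$ be the chain given by Proposition \ref{chain}. Put
\[
\sigma=n^{-6},\qquad t_i=t_1-5(i-1)\sigma,\qquad\theta_i=C_2\sigma^{-2\tau-8}(\delta_i+e^{-\eta n})\qquad(1\leq i\leq N).
\]
Since $N=n^5$ and $\sum_i\delta_i\leq n^{-\tau'}$, we have
\[
t_N\geq t_1-\frac5n,\qquad\sum_{i=1}^N\theta_i\leq C_2n^{\tau'-1}\big(n^{-\tau'}+n^5e^{-\eta n}\big).
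\]
Moreover $S_p(H_{\alpha^N})\geq\frac12e^{n^4}p^{m+e_1}$, by Proposition \ref{chain}(c). So we can fix $m$ with $n$ so large that
\[
t_N\geq1,\qquad\sum_{i=1}^N\theta_i<\ve/2,\qquad S_p(H_{\alpha^N})>M .
\]

\smallskip\noindent
{\bf The first crossing.} Let $i_0\in\{1,\dots,N\}$ be the least index with $S_p(H_{\alpha^{i_0}})>M$. We claim that
\[
\|H_{\alpha^i}-H_{\alpha^0}\|_{t_i}<\frac\ve2+\sum_{j=2}^i\theta_j\qquad\text{for }1\leq i\leq i_0 .
\]
For $i=1$ this follows from \eqref{first} and Proposition \ref{chain}(b). Let $2\leq i\leq i_0$ and assume the claim for $i-1$. Then $\|H_{\alpha^{i-1}}\|_{t_{i-1}}\leq R$, and $S_p(H_{\alpha^{i-1}})\leq M$ by minimality of $i_0$. In view of Proposition \ref{chain}(a), we may apply Proposition \ref{step} with $(\alpha,\beta,\delta,t)=(\alpha^{i-1},\alpha^i,\delta_i,t_{i-1})$. It gives $\|H_{\alpha^i}-H_{\alpha^{i-1}}\|_{t_i}\leq\theta_i$, which proves the claim for $i$.

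The vector $\alpha=\alpha^{i_0}$ is Diophantine and satisfies (a), (b) and (c).
\end{proof}

\subsection{The Baire argument}
Let $D$ be as in Theorem \ref{main}. Let $\mathcal A(D)$ be the Fr\'echet space of holomorphic maps $D\to\bC^2$ that are bounded together with all their derivatives, with the topology of uniform convergence of each derivative. By Lemma \ref{geometry}(a), these maps and all their derivatives are Lipschitz, so they extend continuously to $\overline D$.

Let $\mathcal G(D)\subset B\times\mathcal A(D)$ be the set of pairs $(\alpha,H_\alpha)$ such that $\alpha$ is Diophantine and the domain of convergence of $H_\alpha$ contains $\overline D$. Let $\mathcal K(D)$ be its closure in $B\times\mathcal A(D)$. This space is completely metrizable. By continuity, every $(\alpha,H)\in\mathcal K(D)$ satisfies $H=\id+O(|z|^2)$ and $F_\alpha\circ H=H\circ\Lambda_\alpha$ on $\overline D$.

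\begin{proposition}\label{generic}
There is a dense $G_\delta$ set of pairs $(\alpha,H)\in\mathcal K(D)$ for which $\alpha$ is nonresonant and $S_p(H)=\infty$ for all $p\in\bQ^2_{>0}\setminus\overline D$.
\end{proposition}

\begin{proof}
For each $k\neq0$, the condition $k\cdot\alpha\neq0$ defines an open subset of $\mathcal K(D)$. It contains $\mathcal G(D)$, so it is dense.

For $p\in\bQ^2_{>0}\setminus\overline D$ and an integer $M\geq1$, the set $\{S_p(H)>M\}$ is open by (S1). To see that it is dense, let $(\alpha^0,H_{\alpha^0})\in\mathcal G(D)$. Apply Lemma \ref{geometry}(c), with $W$ the domain of convergence of $H_{\alpha^0}$, and then Proposition \ref{cut} with $\ve\to0$. We obtain pairs $(\alpha,H_\alpha)\in\mathcal G(D)$ with $S_p(H_\alpha)>M$, such that $\alpha\to\alpha^0$ and $H_\alpha\to H_{\alpha^0}$ uniformly on the fixed neighborhood $\bigcup_{r\in\mathcal R}\bD(r)$ of $\overline D$. By Cauchy's inequalities, the convergence also holds in $\mathcal A(D)$.

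Baire's theorem, applied to these countably many dense open sets, finishes the proof.
\end{proof}

\subsection{Identifying the Fatou component}

\begin{proposition}\label{component}
Let $(\alpha,H)$ be a pair as in Proposition \ref{generic}. Then $H$ is a biholomorphism from $D$ onto the component of $\inter K^+(F_\alpha)$ that contains $0$.
\end{proposition}

\begin{proof}
By \eqref{det}, $H(D)$ is open. It is also connected, bounded and invariant, so it lies in a component $U$ of $\inter K^+(F_\alpha)$. By Proposition \ref{henon}, $U$ is bounded, and $F_\alpha$ is an automorphism of $U$ fixing $0$.

The maps $\frac1l\sum_{i=0}^{l-1}\Lambda_\alpha^{-i}\circ F_\alpha^i$ are uniformly bounded on $U$. Let $\varphi\colon U\to\bC^2$ be a locally uniform limit of a subsequence. Their compositions with $H$ are the maps $\frac1l\sum_{i=0}^{l-1}\Lambda_\alpha^{-i}\circ H\circ\Lambda_\alpha^i$, which tend coefficientwise to the identity because $\alpha$ is nonresonant. Hence $\varphi\circ H=\id$ on $D$, and $H$ is injective.

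Suppose that $H(D)\neq U$. Since $U$ is connected, it contains a boundary point of $H(D)$, which has the form $H(z^0)$ with $z^0\in\partial D$. The $\Lambda_\alpha$-orbit of $z^0$ is dense in
\[
\Theta=\{z:|z_1|=|z^0_1|,\ |z_2|=|z^0_2|\}\subset\partial D .
\]
By Proposition \ref{cartan}, the $F_\alpha$-orbit of $H(z^0)$ is relatively compact in $U$. Hence $H(\Theta)\subset U$.

By continuity, the identities $\varphi\circ H=\id$ and $(D\varphi\circ H)\,DH=\mathrm{Id}$ hold on $\Theta$. So $\varphi$ is injective on the compact set $H(\Theta)$ and is a local biholomorphism at each of its points. It therefore maps some neighborhood $U'$ of $H(\Theta)$ biholomorphically onto a neighborhood of $\Theta$. Choose a Reinhardt domain $D'\supset\Theta$ so small that $D'\subset\varphi(U')$ and $H(D'\cap D)\subset U'$. Then $(\varphi|_{U'})^{-1}$ agrees with $H$ on $D'\cap D$, so $H$ extends holomorphically to the Reinhardt domain $D\cup D'$.

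By Proposition \ref{reinhardt}, the Taylor series of $H$ converges absolutely on $D'$. By Lemma \ref{geometry}(b) and (S2), we get $S_p(H)<\infty$ for some $p\in\bQ^2_{>0}\setminus\overline D$. This is a contradiction.
\end{proof}

\subsection{The main results}

\subsubsection{Proof of Theorem \ref{main}}
Let $\alpha^0$ be any Diophantine vector, so that $H_{\alpha^0}$ converges near $0$. For small $c>0$ we have $(\alpha^0,H_{\alpha^0})\in\mathcal G(cD)$, and the maps $z\mapsto c^{-1}H_{\alpha^0}(cz)$ tend to the identity in $\mathcal A(D)$ as $c\to0$. Given a neighborhood $\mathcal N$ of the identity in $\mathcal A(D)$, we may therefore fix $c$ and apply Proposition \ref{generic} to $cD$. We find a pair $(\alpha,H)$ as in that proposition, with $\alpha$ as close to $\alpha^0$ as we wish, such that
\[
g(z):=c^{-1}H(cz)\quad\text{belongs to }\mathcal N .
\]
By Proposition \ref{component}, the map $h=cA_\alpha\circ g$ is a biholomorphism from $D$ onto the component $U_\alpha$ of $\inter K^+(f_\alpha)$ containing $0$, and $f_\alpha\circ h=h\circ\Lambda_\alpha$. The rank is $2$ because $\alpha$ is nonresonant. Since $h\in\mathcal A(D)$, it extends continuously to $\overline D$ together with all its derivatives.

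Take $\mathcal N$ so small that $Dg-\mathrm{Id}$ has Euclidean operator norm at most $\frac18$ on $D$. By Lemma \ref{geometry}(a), $g-\id$ is then $\frac12$-Lipschitz on $\overline D$. So $h$ is injective on $\overline D$, and is a homeomorphism onto $\overline{U_\alpha}$. Diophantine vectors are dense in $\bT^2$, hence so are the parameters $\alpha$ that we have found. \qed

\subsubsection{Proof of Corollary \ref{classification}}
Sufficiency is Theorem \ref{main} with $q(x)=x^d$. Conversely, let $D\ni0$ be a Reinhardt domain and $h\colon D\to U$ a biholomorphism onto a rotation domain. As noted after Proposition \ref{henon}, $U$ is bounded and pseudoconvex. Thus $D$ is pseudoconvex. The identity
\[
Dh(0)\,z=\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}h(e^{i\theta}z)\,d\theta
\]
holds near $0$, hence on all of $D$. Its right side is bounded and $Dh(0)$ is invertible, so $D$ is bounded. \qed

\subsubsection{Proof of Corollary \ref{smooth}}
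In the proof of Theorem \ref{main}, let $D$ be the unit ball. Then $g$ is a $C^\infty$ embedding of the closed ball, and we can take it as $C^2$-close to the identity as we wish. So $g(D)$ is strictly convex with $C^\infty$ boundary, and the same holds for its linear image $U_\alpha$. By Proposition \ref{henon}, $U_\alpha$ is a component of the interior of both closed sets $K^+$ and $K^-$. Hence the invariant sphere $\partial U_\alpha$ lies in $\partial K^+\cap\partial K^-=J$. \qed

\section{Complements and Questions}\label{sec6}

\subsection{Rotation domains without fixed points}\label{exotic}
Rotation domains that contain no periodic point are called exotic. They were observed numerically by Ushiki, and their existence for quadratic H\'enon maps is the subject of work of Krikorian \cite{Krikorian}. They make up the part of Problem \ref{problem} that we leave open.

\begin{question}
Let $D$ be a pseudoconvex Reinhardt domain which is relatively compact in $\bC^\times\times\bC$ and meets $\bC^\times\times\{0\}$. Is $D$ biholomorphic to a rotation domain of some H\'enon map?
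\end{question}

Our proof of Proposition \ref{pole} uses that the coefficients of the linearization are rational functions of the multipliers. We know of no substitute for this in the absence of a fixed point.

\subsection{K3 surfaces}
Cao \cite{Cao} has recently constructed Herman rings for positive entropy automorphisms of projective K3 surfaces. These also have no fixed point, so the same difficulty arises.

\begin{question}
Can a Fatou component of such an automorphism have smooth, strictly pseudoconvex boundary?
\end{question}

\subsection{Diophantine multipliers}
The parameters in Theorem \ref{main} come from Baire's theorem, and the method says nothing about any given $\alpha$.

\begin{question}
Suppose that $\alpha$ is Diophantine. What is the regularity of the boundary of the domain of convergence of $H_\alpha$? Can this domain be biholomorphic to the ball or to the bidisc?
\end{question}

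\end{document}
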